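\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Om}{\Omega}
\newcommand{\de}{\delta}
\newcommand{\De}{\Delta}
\newcommand{\pa}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\ep}{\varepsilon}
\newcommand{\Nu}{\mathrm{Nu}}
\newcommand{\Ra}{\mathrm{Ra}}
\newcommand{\Pra}{\mathrm{Pr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Heat transport at finite Prandtl number]{Heat transport estimate for Rayleigh--B\'enard convection at finite Prandtl number}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The bound $\Nu\le C(\Ra/\Pra)^{1/2}+C\Ra^{1/3}(\log\Ra)^{1/6}$ is proved for Boussinesq convection with no-slip walls.
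It removes the logarithm from the bound of Choffrut, Nobili and Otto when $\Pra\le(\Ra/\log\Ra)^{1/3}$, and it lowers the power of the logarithm for larger $\Pra$.
It holds for weak solutions in a periodic layer, in a closed cell with rigid side walls, and between smooth curved plates.
The proof rests on a weighted maximum modulus estimate for the nonstationary Stokes flow driven by a normal force near the wall.
\end{abstract}

\maketitle

\section{Introduction}

We estimate the heat that a viscous fluid can carry between two rigid plates, that is, the Nusselt number $\Nu$ in terms of the Rayleigh number $\Ra$ and the Prandtl number $\Pra$.
For a horizontal layer, Howard \cite{H} and Doering and Constantin \cite{DC} obtained $\Nu\le C\Ra^{1/2}$ for all $\Pra$.
When $\Pra=\infty$ the velocity solves the stationary Stokes equations and more is known.
Constantin and Doering \cite{CD} found the bound $\Ra^{1/3}(\log\Ra)^{2/3}$, Doering, Otto and Reznikoff \cite{DOR} the bound $(\Ra\log\Ra)^{1/3}$, and Otto and Seis \cite{OS} the bound $(\Ra\log\log\Ra)^{1/3}$.
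The bound $\Ra^{1/3}$ is the result of Chanillo and Malchiodi \cite{CM}.

At finite $\Pra$ one has to deal with inertia and with the nonstationary Stokes equations.
Wang \cite{W} reached the exponent $1/3$, up to logarithms, for very large $\Pra$.
The best general result known to us is that of Choffrut, Nobili and Otto \cite{CNO} for the periodic layer:
\begin{equation}\label{cno}
\Nu\le C\Big(\frac{\Ra\log\Ra}{\Pra}\Big)^{1/2}+C(\Ra\log\Ra)^{1/3}.
\end{equation}
It leaves two questions.
The first is whether $\Nu\le C(\Ra/\Pra)^{1/2}$ holds when the first term dominates.
These are the powers of $\Ra$ and $\Pra$ proposed for the ultimate regime at large $\Pra$ (see \cite{SL}), and because of its logarithm \eqref{cno} does not improve on $\Ra^{1/2}$ at any fixed $\Pra$ as $\Ra\to\infty$.
The second is whether such a bound survives without horizontal periodicity and flatness.
Experiments are made in closed cells, often with corrugated plates.
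Goluskin and Doering \cite{GD} proved $\Nu\le C\Ra^{1/2}$ for rough plates, but with rigid side walls or curved no-slip plates we know no earlier bound that improves on $\Ra^{1/2}$ at large finite $\Pra$.
Both questions are answered affirmatively below.

Let $n=2$ or $3$. We measure time in viscous units and velocity in thermal units, so that the Boussinesq equations read
\begin{equation}\label{maineq}
\begin{array}{ll}
u_t+\Pra^{-1}u\cdot\na u-\De u+\na p=B,\quad \dv u=0 &\mbox{in }\Om\times(0,\infty),\\[1mm]
\Pra\,T_t+u\cdot\na T=\De T,\quad B=\Ra\,T\,\na\Phi&\mbox{in }\Om\times(0,\infty),\\[1mm]
u=0\ \mbox{on }\pa\Om,\quad T=1\ \mbox{on }\Sigma_1,\quad T=0\ \mbox{on }\Sigma_0 .
\end{array}
\end{equation}
The rest of the boundary is insulated. Two kinds of domain are considered.

A \emph{cell} is $\Om=S\times(0,1)$ with coordinates $(x',z)$, plates $\Sigma_1=\{z=0\}$ and $\Sigma_0=\{z=1\}$, and $\Phi=z$.
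The cross section $S$ is a flat torus with arbitrary periods or a bounded Lipschitz domain in ${\bf R}^{n-1}$. We put
$$
\si=\sup_{r>0}\frac{|\{x'\in S:\dist(x',\pa S)<r\}|}{r|S|},
$$
and $\si=0$ for a torus. If $S$ is convex, then $\si\le|\pa S|/|S|$.

A \emph{smooth container} is a bounded $C^\infty$ domain in ${\bf R}^n$ or in ${\bf T}^{n-1}\times{\bf R}$ whose boundary is the disjoint union of two nonempty closed sets $\Sigma_1$ and $\Sigma_0$, together with any $\Phi\in C^\infty(\overline\Om)$.
Spherical shells and periodic layers with smooth corrugated plates are examples.

We work with weak solutions of Leray--Hopf type.
Thus $u$ is solenoidal and lies locally in time in $L^\infty(L^2)\cap L^2(H^1_0)$, while $T$ lies locally in time in $L^2(H^1)$, takes the prescribed values on the plates and satisfies $0\le T\le1$.
For every $\tau>0$ and every smooth solenoidal $\phi$ on $\overline\Om\times[0,\tau]$ which vanishes on $\pa\Om$ and at $t=\tau$,
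\begin{equation}\label{weak}
\int_0^\tau\!\!\int_\Om(-u\cdot\phi_t+\na u:\na\phi)
=\int_\Om u_0\cdot\phi(0)+\int_0^\tau\!\!\int_\Om(B-\Pra^{-1}u\cdot\na u)\cdot\phi ,
\end{equation}
where $u_0\in L^2(\Om)$ is the initial velocity. For every smooth $\zeta(x)$ which vanishes on the plates,
\begin{equation}\label{weakT}
\Pra\,\frac{d}{dt}\int_\Om T\zeta=\int_\Om(uT-\na T)\cdot\na\zeta .
\end{equation}
Finally we require the energy inequality
\begin{equation}\label{energy}
\int_0^\tau\!\!\int_\Om|\na u|^2\le\frac12\int_\Om|u_0|^2+\int_0^\tau\!\!\int_\Om B\cdot u .
\end{equation}
Write $\langle h\rangle=\limsup_{\tau\to\infty}(\tau|\Om|)^{-1}\int_0^\tau\int_\Om h$. The Nusselt number is
\begin{equation}\label{nu}
\Nu=\langle(uT-\na T)\cdot\na\zeta\rangle,\qquad \zeta=0\mbox{ on }\Sigma_1,\quad\zeta=1\mbox{ on }\Sigma_0 .
\end{equation}
By \eqref{weakT} it does not depend on the smooth function $\zeta$.
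In a cell, the choice $\zeta=z$ gives the usual formula $\Nu=1+\langle wT\rangle$, where $w$ is the vertical velocity.

\begin{theo}\label{theorem1}
Let $\Ra\ge2$ and $0<\Pra<\infty$, and let $(u,T)$ be a weak solution of \eqref{maineq}.
If $\Om$ is a cell, then
\begin{equation}\label{main}
\Nu\le C\Big(\frac{\Ra}{\Pra}\Big)^{1/2}+C\,\Ra^{1/3}\big(\si+\sqrt{\log\Ra}\,\big)^{1/3}
\end{equation}
with an absolute constant $C$.
If $\Om$ is a smooth container, then \eqref{main} holds with $\si=0$ and a constant depending only on $\Om$ and $\Phi$.
\end{theo}

Comparing the two terms gives the following statement.

\begin{coro}\label{theorem2}
In any cell or smooth container there is a constant $C$, independent of $\Ra\ge2$, of $\Pra$ and of the solution, such that
$$
\Nu\le\begin{cases}
C(\Ra/\Pra)^{1/2}&\mbox{if }\Pra\le(\Ra/\log\Ra)^{1/3},\\
C\Ra^{1/3}(\log\Ra)^{1/6}&\mbox{if }\Pra\ge(\Ra/\log\Ra)^{1/3}.
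\end{cases}
$$
\end{coro}

We do not remove the factor $(\log\Ra)^{1/6}$ in the second range.
In the special case of the periodic layer at $\Pra=\infty$, the bounds of \cite{OS,CM} therefore remain stronger.

The method comes from the maximum modulus estimate of Chang and Choe \cite{CC}.
They separate from the Stokes Poisson kernel the gradient terms generated by the normal data.
What remains is built from the heat kernel and the harmonic kernel, and they bound its $L^1$ norm in $(x',t)$ at each height.
Curved boundaries are then reached by flattening.
We apply this scheme to the backward Stokes flow $\phi$ driven by a normal force of size $1/\de$ in a layer of thickness $\de$ near the wall, and obtain
$$
|\phi(x',z,t)|\le C\de^2/(z+\de)
$$
without a logarithm. This $\phi$ is used as a test field in \eqref{weak}.

Several ingredients are taken from earlier work.
The reduction of $\Nu$ to the size of the normal velocity near a plate goes back to \cite{CD}.
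The use of Hardy's inequality for the inertial term and of horizontal frequency bands is from \cite{CNO}.
The factorization of the Stokes operator is that of Ukai \cite{U} and also appears in \cite{CNO}.
The new points are that each band is followed as a function of the height, so that the bands can be summed without loss, and that the test field can be localized with errors controlled by the dissipation alone.
The same estimate also gives a bound of order $\Pra^{1/3}$ for forced convection (Corollary \ref{forced}).

\section{Kernels on the half space}

Let $X$ be ${\bf R}^{n-1}$, a flat torus, or, for use in Section 5, a closed smooth hypersurface with its induced metric.
We work on the product $X\times(0,\infty)$ with coordinates $(x',z)$.
A prime denotes horizontal components and derivatives, $e_n$ is the unit vector in the $z$ direction, and
$$
\La=(-\De')^{1/2},\qquad\De=\De'+\pa_z^2=(\pa_z-\La)(\pa_z+\La).
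$$
The numbers $\tau>0$ and $0<\de\le1/8$ are fixed, and $k\ge1$ is always a power of $2$.
Constants do not depend on $\tau$, $\de$ or $k$. They are absolute when $X$ is flat.

Choose $\beta\in C_c^\infty((1/2,2))$ with $0\le\beta\le1$ and $\sum_{j\in{\bf Z}}\beta(2^{-j}r)=1$ for $r>0$, and put $\Pi_k=\beta(\La/k)$.
We say that $h$ is in the band $k$ if its horizontal spectrum lies in $\{k/2\le\La\le2k\}$.
For functions on $X\times(0,\tau)$, let $\|\cdot\|_Y$ be the $L^2$ norm, the $L^\infty$ norm or, when $X={\bf R}^{n-1}$, the weighted norm
\begin{equation}\label{weight}
\|h\|_Y=\big\|(1+k\dist(x',G))^2h\big\|_{L^\infty},
\end{equation}
where $G\subset X$ is any nonempty set.
Then $\|\Pi_kh\|_Y\le C\|h\|_Y$. For $h$ in the band $k$, for $y,s\ge0$ and for $1\le j\le3$,
\begin{equation}\label{band}
\begin{gathered}
\|e^{-y\La}h\|_Y\le Ce^{-ky/4}\|h\|_Y,\qquad
\|e^{s\De'}h\|_Y\le Ce^{-k^2s/16}\|h\|_Y,\\
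\|(\na')^jh\|_Y+\|\La^jh\|_Y\le Ck^j\|h\|_Y .
\end{gathered}
\end{equation}
To see this, take $\tilde\beta\in C_c^\infty((1/3,3))$ equal to $1$ on $[1/2,2]$. The functions
$$
e^{a/4}e^{-ar}\tilde\beta(r),\qquad e^{a/16}e^{-ar^2}\tilde\beta(r),\qquad r^j\tilde\beta(r)\qquad(a\ge0)
$$
form a bounded set in $C_c^\infty((1/3,3))$.
If $X$ is flat, each operator in \eqref{band}, divided by the stated factor, is therefore a convolution on ${\bf R}^{n-1}$ with a kernel bounded by $Ck^{n-1}(1+k|x'|)^{-n-2}$.
Such a convolution is bounded in each of the three norms.

On a closed manifold we use the following fact \cite[Corollary 2.2]{BGT}: for $b\in C_c^\infty({\bf R})$, the operators $b(k^{-2}\De')$ are bounded on $L^p(X)$, $1\le p\le\infty$, uniformly in $k\ge1$.
By the uniform boundedness principle the bound is also uniform for $b$ in a bounded set.
The estimate for $(\na')^jh$ then follows from those for the powers of $\De'$ by interior elliptic estimates on balls of radius comparable to $1/k$.

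Let $\Gamma(z,s)=(4\pi s)^{-1/2}e^{-z^2/4s}$ and $D(z,y,s)=\Gamma(z-y,s)-\Gamma(z+y,s)$.
For $a>0$ and $z\ne0$ we have
$$
\int_0^\infty e^{-a^2s}\Gamma(z,s)\,ds=\frac{e^{-a|z|}}{2a},\qquad
\int_0^\infty e^{-a^2s}|\pa_z\Gamma(z,s)|\,ds=\frac{e^{-a|z|}}2 .
$$
Taking $a=k/4$, we get for $z,y>0$
\begin{equation}\label{heat}
\begin{aligned}
\int_0^\infty e^{-k^2s/16}D(z,y,s)\,ds&\le\min(y,2/k)\,e^{-k|z-y|/4},\\
\int_0^\infty e^{-k^2s/16}|\pa_zD(z,y,s)|\,ds&\le e^{-k|z-y|/4}.
\end{aligned}
\end{equation}

Call $\te$ \emph{admissible} if it has compact support in $X\times(\de,2\de)\times(0,\tau)$ and is bounded together with all its derivatives in $z$ and $t$.
For such a function we define, suppressing $x'$,
\begin{equation}\label{representation}
\begin{aligned}
f&=\de^{-1}\Pi_k\te,\qquad F(z,t)=\int_z^\infty e^{-(y-z)\La}f(y,t)\,dy,\\
v(z,t)&=\int_0^{\tau-t}\!\!\int_0^{2\de}D(z,y,s)\,e^{s\De'}F(y,t+s)\,dy\,ds,\\
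\psi(z,t)&=\int_0^ze^{-(z-y)\La}v(y,t)\,dy .
\end{aligned}
\end{equation}
These functions are in the band $k$, are smooth up to $z=0$ and vanish near $t=\tau$.
Moreover $F=0$ for $z\ge2\de$, $v=0$ at $z=0$, and
$$
(\La-\pa_z)F=f,\qquad(\pa_t+\De)v=-F,\qquad(\pa_z+\La)\psi=v .
$$
Consequently
\begin{equation}\label{psi}
(\pa_t+\De)\De\psi=f,\qquad\psi=\pa_z\psi=0\quad\mbox{at }z=0 .
\end{equation}
The function $H=(\pa_t+\De)\psi$ satisfies $(\pa_z+\La)H=-F$ and equals $\pa_zv$ at $z=0$. Hence
\begin{equation}\label{H}
H(z)=e^{-z\La}\pa_zv(0)-\int_0^ze^{-(z-y)\La}F(y)\,dy .
\end{equation}

For a scalar function $\chi$ we introduce the solenoidal field
$$
\cP\chi=(\na'\pa_z\chi,-\De'\chi)=\na\pa_z\chi-(\De\chi)e_n .
$$
By \eqref{psi}, $\cP\psi$ is the backward Stokes flow with force $fe_n$ and zero boundary values.
The identity $fe_n=-\na F+(\na'F,\La F)$ shows the role of $F$.
The gradient part of the normal force goes into the pressure, and the remainder carries a horizontal derivative.

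\section{Maximum modulus estimate in the half space}

We write
$$
\ell_k=\min(\de,1/k),\qquad E_k(z)=e^{-k(z-2\de)_+/8}.
$$
All later estimates come from the next lemma, which records the size of one band at each height.

\begin{lemm}\label{key}
Let $\te$ be admissible and $A=\sup_z\|F(z)\|_Y$. Then
\begin{equation}\label{A}
A\le\frac C\de\int_\de^{2\de}\|\Pi_k\te(y)\|_Y\,dy,\qquad
A\le\frac{C\ell_k}\de\sup_y\|\te(y)\|_Y,
\end{equation}
and for every $z\ge0$
\begin{equation}\label{bounds}
\begin{aligned}
k\|\psi(z)\|_Y+\|\pa_z\psi(z)\|_Y&\le C\ell_k^2AE_k(z),\\
\|\pa_z^2\psi(z)\|_Y+\|H(z)\|_Y&\le C\ell_kAE_k(z).
\end{aligned}
\end{equation}
The same bounds hold after $j\le3$ horizontal derivatives, with an additional factor $k^j$.
\end{lemm}

Summation over the bands gives the maximum modulus estimate.
We allow a different datum and a different cutoff in each band.

\begin{theo}\label{halfspace}
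For $k$ in a finite set, let $\te_k$ be admissible with $|\te_k|\le1$, and let $\psi_k$ be given by \eqref{representation}.
Let $\eta_k(x',z)$ be smooth with $|\na^j\eta_k|\le Ck^j$ for $0\le j\le4$, and put $\phi_k=\cP(\eta_k\psi_k)$. Then
\begin{equation}\label{maxmod}
\sum_k|\phi_k(x',z,t)|\le\frac{C\de^2}{z+\de}.
\end{equation}
Furthermore, with norms taken on $X\times(0,\tau)$,
\begin{equation}\label{L1}
\begin{aligned}
\int_0^\infty\|\phi_k(z)\|_{L^2}\,dz&\le C\de\int_\de^{2\de}\|\Pi_k\te_k(y)\|_{L^2}\,dy&&\mbox{if }k\de\le1,\\
\int_0^\infty\|\phi_k(z)\|_{L^\infty}\,dz&\le Ck^{-2}&&\mbox{if }k\de>1 .
\end{aligned}
\end{equation}
\end{theo}

\noindent{\bf Proof of Lemma \ref{key}.}
By \eqref{band},
$$
\|F(z)\|_Y\le\frac C\de\int_z^\infty e^{-k(y-z)/4}\|\Pi_k\te(y)\|_Y\,dy .
$$
Since $\te$ is supported in $\de<y<2\de$, both inequalities in \eqref{A} follow. Next observe that
$$
I(z):=\int_0^{2\de}e^{-k|z-y|/4}\,dy\le C\ell_kE_k(z).
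$$
A shift in time does not increase the norm of a function extended by zero beyond $\tau$.
So Minkowski's inequality, \eqref{band} and \eqref{heat} give
\begin{equation}\label{v}
\begin{aligned}
\|v(z)\|_Y&\le C\ell_kAI(z)\le C\ell_k^2AE_k(z),\\
\|\pa_zv(z)\|_Y&\le CAI(z)\le C\ell_kAE_k(z).
\end{aligned}
\end{equation}
For $y\le z$ we have $E_k(y)\le e^{k(z-y)/8}E_k(z)$, and thus
$$
\|\psi(z)\|_Y\le C\ell_k^2A\int_0^ze^{-k(z-y)/4}E_k(y)\,dy\le Ck^{-1}\ell_k^2AE_k(z).
$$
The bounds for $\pa_z\psi=v-\La\psi$ and $\pa_z^2\psi=\pa_zv-\La\pa_z\psi$ follow from \eqref{v}, \eqref{band} and $k\ell_k\le1$.
From \eqref{H} we obtain
$$
\|H(z)\|_Y\le Ce^{-kz/4}\ell_kA+CAI(z)\le C\ell_kAE_k(z).
$$
The last assertion follows from \eqref{band}, because all the functions are in the band $k$.
\hfill$\Box$

\medskip
\noindent{\bf Proof of Theorem \ref{halfspace}.}
The operator $\cP$ is of second order and contains at most one derivative in $z$.
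By the Leibniz rule and Lemma \ref{key},
\begin{equation}\label{phik}
\|\phi_k(z)\|_Y\le Ck\ell_k^2A_kE_k(z),
\end{equation}
where $A_k$ is the quantity $A$ for $\te_k$.
For $Y=L^\infty$ we have $A_k\le C\ell_k/\de$. Hence
$$
|\phi_k|\le Ck\de^2e^{-kz/8}\quad\mbox{if }k\de\le1,\qquad
|\phi_k|\le Ck^{-2}\de^{-1}E_k(z)\quad\mbox{if }k\de>1 .
$$
Since $k$ runs over powers of $2$, we have $\sum_{k\de\le1}k(z+\de)e^{-kz/8}\le C$.
For $k\de>1$ we have $(z+\de)E_k(z)\le C\de$, and $\sum_{k\de>1}k^{-2}\le C\de^2$. This proves \eqref{maxmod}.

Finally $\int_0^\infty E_k\,dz\le C(\de+1/k)$.
The first line of \eqref{L1} follows from \eqref{phik} with $Y=L^2$ and the first inequality in \eqref{A}.
The second line follows from the pointwise bound above.
\hfill$\Box$

\section{Heat transport estimate in a cell}

Let $\Om=S\times(0,1)$. We set
$$
\ep=\langle|\na u|^2\rangle,\qquad Q=\de^{-1}\langle{\bf 1}_{\{\de<z<2\de\}}|w|\rangle .
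$$
If $B$ is bounded, then $\ep$ is finite by \eqref{energy} and the Poincar\'e inequality.
The following estimate of the normal velocity does not use the temperature equation.

\begin{lemm}\label{wall}
Let $u$ satisfy \eqref{weak} and \eqref{energy} with any bounded force $B$. Then for $0<\de\le1/8$
\begin{equation}\label{wallest}
Q\le C\Big(\frac{\de^2\ep}{\Pra}+\de(1+\si)^{1/2}\ep^{1/2}
+\de^2\big(\si+\log\tfrac1\de\big)^{1/2}\|B\|_{L^\infty}\Big),
\end{equation}
where $C$ is an absolute constant.
\end{lemm}

\begin{proof}
Take $X=S$ if $S$ is a torus. Otherwise take $X={\bf R}^{n-1}$ and extend $u$ by zero to $X\times(0,1)$.
Fix $\tau$, and put $m=\tau|S|$ and $\cE=\|\na u\|_{L^2(\Om\times(0,\tau))}$.
The symbol $\iint$ denotes integration over $\Om\times(0,\tau)$.
We shall prove that, for every $\te\in C_c^\infty(S\times(\de,2\de)\times(0,\tau))$ with $|\te|\le1$,
\begin{equation}\label{goal}
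\begin{aligned}
\frac1\de\iint w\te\le C\Big(&\frac{\de^2\cE^2}{\Pra}+\de(1+\si)^{1/2}m^{1/2}\cE\\
&+\de^2\big(\si+\log\tfrac1\de\big)^{1/2}m\|B\|_{L^\infty}+\de\|u_0\|_{L^1}\Big).
\end{aligned}
\end{equation}
Taking the supremum over $\te$, dividing by $m$ and letting $\tau\to\infty$ then gives \eqref{wallest}.
We use repeatedly Hardy's inequality $\|u/z\|_{L^2(\Om\times(0,\tau))}\le2\cE$.

\smallskip
\emph{Step 1: low frequencies and the strip along the side wall.}
Let $k_0$ be the power of $2$ with $\de^{-1/2}\le k_0<2\de^{-1/2}$. For $k\ge k_0$ define
$$
d_k=\de\max\{1,(k\de)^{-3/2}\},\qquad\gamma_k=\min\{k\de,(k\de)^{-1}\}^{1/4},
$$
$$
S_k=\{x'\in S:\dist(x',\pa S)\ge2d_k\},\qquad U_k=\{x'\in S:\dist(x',\pa S)<d_k\}.
$$
For a torus, $S_k=S$ and $U_k=\emptyset$.
Note that $kd_k\ge1$, $\sum_k\gamma_k\le C$ and $|U_k|\le|S\setminus S_k|\le2\si d_k|S|$.

Put $\te_k=\te{\bf 1}_{S_k}$, $f_k=\de^{-1}\Pi_k\te_k$ and $\Pi_{\rm low}=I-\sum_{k\ge k_0}\Pi_k$.
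Since $\Pi_k$ is symmetric,
\begin{equation}\label{split}
\frac1\de\iint w\te=\frac1\de\iint(\Pi_{\rm low}w)\te
+\sum_{k\ge k_0}\frac1\de\iint(\Pi_kw)(\te-\te_k)+\sum_{k\ge k_0}\iint wf_k .
\end{equation}
We have $w(z)=-\int_0^z\dv'u'(y)\,dy$ and $\|u'(y)\|_{L^2(X\times(0,\tau))}\le y^{1/2}\cE$. Thus, for $z\le2\de$,
$$
\|\Pi_kw(z)\|_{L^2(X\times(0,\tau))}\le Ck\de^{3/2}\cE ,
$$
and the same bound holds for $\Pi_{\rm low}w$ with $k_0$ in place of $k$.
So the first term on the right of \eqref{split} is at most $C\de m^{1/2}\cE$.

If $k\de\le1$, the $k$-th term of the first sum is bounded in modulus by
$$
Ck\de^{3/2}(\si d_km)^{1/2}\cE=C\de(k\de)^{1/4}(\si m)^{1/2}\cE .
$$
If $k\de>1$, we use instead that $\Pi_kw$ has norm at most $Ck^{-1}\cE$ in $L^2(X\times(0,1)\times(0,\tau))$.
This gives the bound $C\de(k\de)^{-1}(\si m)^{1/2}\cE$.
Hence the first sum converges and is at most $C\de(\si m)^{1/2}\cE$.
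It remains to bound the partial sums $\sum_{k_0\le k\le K}\iint wf_k$ uniformly in $K$.

\smallskip
\emph{Step 2: the test field.}
Let $\eta_k(x',z)$ be the product of two smooth cutoffs with values in $[0,1]$.
The horizontal one is supported in $S$, equals $1$ on $S\setminus U_k$ and has derivatives of order $j$ bounded by $Cd_k^{-j}$.
The vertical one equals $1$ for $z\le1/2$ and vanishes for $z\ge3/4$.
Then $|\na^j\eta_k|\le Ck^j$.
With $\psi_k$ constructed from $\te_k$, put
$$
\chi=\sum_{k_0\le k\le K}\eta_k\psi_k,\qquad\phi=\cP\chi .
$$
The field $\phi$ is smooth and solenoidal, and it vanishes on $\pa\Om$ and at $t=\tau$.
Because $u$ is orthogonal to gradients, the left side of \eqref{weak} equals
\begin{equation}\label{left}
-\iint u\cdot\cP(\pa_t+\De)\chi=\iint w\,(\pa_t+\De)\De\chi .
\end{equation}

We estimate the right side of \eqref{weak}. By \eqref{maxmod} and Hardy's inequality,
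\begin{equation}\label{inertia}
\Big|\iint(u\cdot\na u)\cdot\phi\Big|\le C\de^2\iint\frac{|u|}z|\na u|\le C\de^2\cE^2,
\qquad\Big|\int_\Om u_0\cdot\phi(0)\Big|\le C\de\|u_0\|_{L^1}.
\end{equation}
For the force we apply \eqref{L1} and the Cauchy--Schwarz inequality on $S\times(0,\tau)$:
$$
\iint|\phi|\le C\de^2m+C\de m^{1/2}\int_\de^{2\de}\sum_{k_0\le k\le1/\de}\|\Pi_k\te_k(y)\|_{L^2}\,dy .
$$
Here $\|\Pi_k\te_k(y)\|_{L^2}\le\|\Pi_k\te(y)\|_{L^2}+C(\si d_km)^{1/2}$.
The sum has at most $C\log(1/\de)$ terms, and
$$
\sum_k\|\Pi_k\te(y)\|_{L^2}^2\le\|\te(y)\|_{L^2}^2\le m,\qquad\sum_{k_0\le k\le1/\de}d_k^{1/2}\le C\de^{1/8}.
$$
Therefore
\begin{equation}\label{force}
\Big|\iint B\cdot\phi\Big|\le C\de^2\big(\si+\log\tfrac1\de\big)^{1/2}m\|B\|_{L^\infty}.
\end{equation}

\smallskip
\emph{Step 3: the cutoff errors.}
We omit the index $k$ on $\eta$, $\psi$, $f$ and $H$. The Leibniz rule and \eqref{psi} give
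\begin{equation}\label{comm}
(\pa_t+\De)\De(\eta\psi)=f-(1-\eta)f+\dv R_1+R_0,
\end{equation}
where
\begin{align*}
R_1&=2(\De\psi+H)\na\eta,\\
R_0&=-(\De\psi+H)\De\eta+4\na^2\eta:\na^2\psi+4\na\De\eta\cdot\na\psi+\psi\De^2\eta .
\end{align*}
We integrate $\dv R_1$ by parts and use Hardy's inequality.
The last three terms of \eqref{comm} then contribute to \eqref{left} at most $C\rho_k\cE$, where
$$
\rho_k=\|R_1\|_{L^2}+\|zR_0\|_{L^2}+\|z(1-\eta)f\|_{L^2}
$$
and the norms are taken on $\Om\times(0,\tau)$.

First consider $x'\in U_k$. We may suppose that $S_k$ is not empty, since otherwise $\te_k=0$.
Apply Lemma \ref{key} in the norm \eqref{weight} with $G=S_k$.
The weight equals $1$ on $S_k$ and is at least $(kd_k)^2$ on $U_k$. Hence on $U_k$
$$
|R_1|+k^{-1}|R_0|\le Ck\ell_k^2\de^{-1}(kd_k)^{-2}E_k(z),\qquad
|f|\le C\de^{-1}(kd_k)^{-2}{\bf 1}_{\{\de<z<2\de\}} .
$$
The contribution of $U_k$ to $\rho_k$ is thus at most
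$$
C(\si d_km)^{1/2}(kd_k)^{-2}\Big(k\ell_k^2\de^{-1}\|(1+kz)E_k\|_{L^2(0,\infty)}+\de^{1/2}\Big).
$$
If $k\de\le1$, the norm in the bracket is at most $Ck^{-1/2}$ and $kd_k=(k\de)^{-1/2}$.
The expression is then bounded by $C\de(\si m)^{1/2}\big((k\de)^{3/4}+(k\de)^{1/4}\big)$.
If $k\de>1$, that norm is at most $Ck\de^{3/2}$ and $d_k=\de$, which gives $C\de(\si m)^{1/2}(k\de)^{-2}$.
In both cases the contribution is at most $C\de(\si m)^{1/2}\gamma_k$.

For $x'\in S\setminus U_k$ we have $(1-\eta)f=0$, and $R_0$, $R_1$ vanish unless $1/2\le z\le3/4$.
There $E_k\le e^{-k/32}$, so Lemma \ref{key} with $Y=L^\infty$ yields
$$
|R_1|+|R_0|\le C\de k^2e^{-k/32}.
$$
Summing over $k$, we arrive at
\begin{equation}\label{rho}
\sum_k\rho_k\le C\de(1+\si)^{1/2}m^{1/2}.
\end{equation}
Now \eqref{weak} and \eqref{left}--\eqref{rho} bound $\sum_{k_0\le k\le K}\iint wf_k$ by the right side of \eqref{goal}, uniformly in $K$.
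Together with Step 1 this proves \eqref{goal}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{theorem1} for a cell.}
Fix a smooth function $c$ with $0\le c\le1$, $c=0$ on $(-\infty,1]$ and $c=1$ on $[2,\infty)$.
Take $\zeta=c(z/\de)$ in \eqref{nu} and integrate the term containing $\na T$ by parts.
Since $0\le T\le1$, we find $\Nu\le C(Q+1/\de)$.
By \eqref{energy}, $\ep\le\Ra\langle wT\rangle\le\Ra\,\Nu$. So the finite number $N=Q+1/\de$ satisfies
\begin{equation}\label{N}
\Nu\le CN,\qquad\ep\le C\Ra\,N .
\end{equation}
Lemma \ref{wall}, \eqref{N} and Young's inequality give
$$
N\le\frac1\de+\Big(\frac14+C_1\frac{\de^2\Ra}{\Pra}\Big)N+C\de^2\Ra\Big(\si+\sqrt{\log(1/\de)}\Big).
$$
Put $M=\si+\sqrt{\log\Ra}$ and choose
\begin{equation}\label{choice}
\de_1=\min\Big\{\frac18,(\Ra\,M)^{-1/3}\Big\},\qquad
\de=\min\Big\{\de_1,\Big(\frac{\Pra}{4C_1\Ra}\Big)^{1/2}\Big\}.
\end{equation}
The multiple of $N$ on the right is absorbed.
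The function $\de^2\sqrt{\log(1/\de)}$ increases on $(0,1/8]$, and $\log(1/\de_1)\le CM^2$. Hence
$$
N\le\frac2\de+C\de_1^2\,\Ra\,M\le C\Big(\frac{\Ra}{\Pra}\Big)^{1/2}+C(\Ra\,M)^{1/3},
$$
which proves \eqref{main}.
\hfill$\Box$

\medskip
When there is no buoyancy, no logarithm appears.
In the next statement $R$ is the Reynolds number formed with the mean dissipation rate.

\begin{coro}\label{forced}
Let $S$ be a torus, and replace $B$ in \eqref{maineq} by a constant horizontal vector.
Define $R$ by $\ep=\Pra^2R^3$. Then, with an absolute constant $C$,
$$
\Nu\le C\big(1+\Pra^{1/3}R+\Pra^{1/2}R^{3/4}\big).
$$
In particular $\Nu\le C\Pra^{1/3}R$ when $1\le\Pra\le R^{3/2}$.
\end{coro}

\begin{proof}
The horizontal part of the test field $\phi$ is the horizontal gradient of a periodic function, so $\iint B\cdot\phi=0$.
The proof of Lemma \ref{wall} and the inequality $\Nu\le C(Q+1/\de)$ give
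$$
\Nu\le C\big(\de^{-1}+\de^2\ep/\Pra+\de\ep^{1/2}\big).
$$
Choose $\de^{-1}=\max\{8,(\ep/\Pra)^{1/3},\ep^{1/4}\}$.
\end{proof}

\section{Heat transport estimate in a smooth container}

Let $\Om$ be a smooth container. Constants now depend on $\Om$ and $\Phi$.
Put $X=\pa\Om$ and $z=\dist(x,\pa\Om)$.
For some $z_0\le1$, normal coordinates identify the collar $\{z\le z_0\}$ with $X\times[0,z_0]$.
We put $w=u\cdot\na z$ in the collar and define $Q$ and $\ep$ as in Section 4.

\begin{lemm}\label{curved}
For $0<\de\le z_0/8$, the estimate \eqref{wallest} holds in $\Om$ with $\si=0$.
\end{lemm}

\begin{proof}
On the collar we have the Euclidean metric $g$ and the product metric $g_0$ of Section 2. They agree at $z=0$.
Let $J$ be the ratio of their volume elements, so that $dV=J\,dV_0$.
A field $a$ is solenoidal for $g$ exactly when $Ja$ is solenoidal for $g_0$.
Thus $\tilde u=Ju$ is solenoidal for $g_0$, vanishes at $z=0$ and has normal component $\tilde w=Jw$.
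By Hardy's inequality,
\begin{equation}\label{hardy}
\|\na\tilde u\|_{L^2}+\|\tilde u/z\|_{L^2}\le C\cE .
\end{equation}
Here and below the norms are taken on the collar times $(0,\tau)$.

We repeat the proof of Lemma \ref{wall} for $\tilde u$ on the product.
We take $\te_k=\te$ and $\eta_k=\eta(z)$, where $\eta=1$ for $z\le z_0/2$ and $\eta=0$ for $z\ge3z_0/4$.
Steps 1 and 3 apply as for a torus, with $e^{-kz_0/32}$ in place of $e^{-k/32}$.
In Step 2 we insert $J^{-1}\phi$ in \eqref{weak}, where $\phi=\cP\chi$ is formed with $g_0$.
The bounds \eqref{inertia} and \eqref{force} are unchanged.
It remains to replace the identity \eqref{left}.
Denoting the left side of \eqref{weak} by $L$, we claim that
\begin{equation}\label{perturbation}
\Big|L-\iint\tilde w\,(\pa_t+\De)\De\chi\,dV_0\,dt\Big|\le C\de\tau^{1/2}\cE ,
\end{equation}
where $\De$ is the Laplacian of $g_0$. This error has the size of the second term in \eqref{goal}, so the claim implies the lemma.

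Define the smooth endomorphism $\mathcal M$ by $g_0(\mathcal Ma,b)=J^{-1}g(a,b)$. Then $\mathcal M=I+O(z)$.
The time derivative term in $L$ is
$$
-\iint g_0(\mathcal M\tilde u,\cP\chi_t)\,dV_0\,dt .
$$
The identity matrix contributes $\iint\tilde w\De\chi_t\,dV_0\,dt$.
In the remaining part we write $\cP\chi_t=(\pa_z\na'\chi_t,-\dv'\na'\chi_t)$ and integrate by parts once.
Since $|\na((\mathcal M-I)\tilde u)|\le C(z|\na\tilde u|+|\tilde u|)$, this part is at most $C\cE\|z\na'\chi_t\|_{L^2}$ by \eqref{hardy}.

For the viscous term we identify vector fields with one-forms by $g_0$.
The one-forms associated by $g$ with $u$ and $J^{-1}\phi$ are $\mathcal M\tilde u$ and $\mathcal M\phi$.
Both fields are solenoidal and vanish on $\pa\Om$, so
$$
\int_\Om\na u:\na(J^{-1}\phi)\,dV=\int\big(d(\mathcal M\tilde u),d(\mathcal M\phi)\big)_g\,dV .
$$
This differs from $\int(d\tilde u,d\phi)_{g_0}\,dV_0$ by at most
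$$
C\int\big(z|\na\tilde u||\na\phi|+|\tilde u||\na\phi|+|\na\tilde u||\phi|+|\tilde u||\phi|\big)\,dV_0 .
$$
After integration in time this is bounded by $C\cE(\|z\na\phi\|_{L^2}+\|\phi\|_{L^2})$.
On the product, $d^*d(h\,dz)=-(\De h)\,dz+d\pa_zh$ for every function $h$.
Since $\phi=d\pa_z\chi-(\De\chi)\,dz$, we obtain $d^*d\phi=-\cP\De\chi$, and therefore
$$
\int(d\tilde u,d\phi)_{g_0}\,dV_0=\int\tilde w\,\De^2\chi\,dV_0 .
$$

It follows that the left side of \eqref{perturbation} is at most
$$
C\cE\sum_k\Big(\|z\na\phi_k\|_{L^2}+\|z\eta\na'\pa_t\psi_k\|_{L^2}+\|\phi_k\|_{L^2}\Big).
$$
Because $\pa_t\psi_k=H_k-\De\psi_k$, Lemma \ref{key} with $Y=L^\infty$ gives
$$
|\na\phi_k|+|\na'\pa_t\psi_k|\le Ck\ell_k^2\de^{-1}E_k(z),\qquad|\phi_k|\le Ck\ell_k^3\de^{-1}E_k(z).
$$
The $k$-th term of the sum is thus at most $C\tau^{1/2}\de k^{-1/2}$ if $k\de\le1$, and at most $C\tau^{1/2}\de^{3/2}(k\de)^{-1}$ if $k\de>1$.
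Summation over $k$ proves \eqref{perturbation}.
\end{proof}

\noindent{\bf Proof of Theorem \ref{theorem1} for a smooth container.}
Put $N=Q+1/\de$. It is enough to establish \eqref{N} whenever $\de\le z_0/8$ and $\Ra\,\de^3\le2$.
Indeed, we may then conclude as in Section 4, using Lemma \ref{curved} and replacing $1/8$ by $z_0/8$ in \eqref{choice}.

In \eqref{nu} take $\zeta=c(z/\de)$ in the collar of $\Sigma_1$ and $\zeta=1$ elsewhere.
Then $\int_\Om|\De\zeta|\le C/\de$, and we get $\Nu\le CN$.

Next let $c_\de=c(z/\de)$ in the whole collar and $c_\de=1$ elsewhere.
The function $c_\de\Phi$ vanishes near $\pa\Om$, so \eqref{weakT} gives
$$
\langle Tu\cdot\na(c_\de\Phi)\rangle=\langle-T\De(c_\de\Phi)\rangle\le C/\de .
$$
We write $\na\Phi=\na(c_\de\Phi)-\Phi\na c_\de+(1-c_\de)\na\Phi$ and use
$$
|u\cdot\na c_\de|\le C\de^{-1}{\bf 1}_{\{\de<z<2\de\}}|w|,\qquad
\int_{\{z<2\de\}}|u|\le C\de^{3/2}\|\na u\|_{L^2(\Om)} .
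$$
The energy inequality \eqref{energy} now yields
$$
\ep\le\Ra\langle Tu\cdot\na\Phi\rangle\le C\Ra\big(N+\de^{3/2}\ep^{1/2}\big).
$$
Hence $\ep\le C\Ra\,N+C\Ra^2\de^3\le C\Ra\,N$, because $\Ra\,\de^3\le2$ and $N\ge1$.
This is \eqref{N}, and Theorem \ref{theorem1} is proved.

For Corollary \ref{theorem2}, note that $\si$ is fixed and that $(\Ra/\Pra)^{1/2}\ge\Ra^{1/3}(\log\Ra)^{1/6}$ exactly when $\Pra\le(\Ra/\log\Ra)^{1/3}$.
\hfill$\Box$

\end{document}
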